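# Centrally symmetric λ-surfaces of least Gaussian area

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the λ-surfaces which solve the Gaussian isoperimetric problem among centrally symmetric sets in $\mathbb R^3$. For every prescribed volume, each minimizer is a ball, a solid round cylinder, a slab, or the complement of one of these. This proves the symmetric Gaussian isoperimetric conjecture of Barthe and Heilman in dimension three. The main outside ingredient is Viana's theorem on real projective spaces.

## 1. Introduction

The boundary $\Sigma$ of a smooth domain $E\subset\mathbb R^d$ is a *λ-hypersurface* when
$$H-\langle X,\nu\rangle=\lambda \tag{1.1}$$
for a constant $\lambda$. Here $X$ is the position vector, $\nu$ is the outward unit normal and $H=\operatorname{div}\nu$. Let $\gamma$ be the standard Gaussian measure and $P$ the Gaussian perimeter. Equation (1.1) says that $E$ is a critical point of $P$ under the constraint $\gamma(E)=v$; see [CW, MR].

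We call $E$ *symmetric* if $E=-E$. In $\mathbb R^3$, the elementary symmetric solutions bound

- the slab $B^1_r\times\mathbb R^2$,
- the solid cylinder $B^2_r\times\mathbb R$,
- the ball $B^3_r$.

In any dimension, we call a rotation of $B^k_r\times\mathbb R^{d-k}$ a *round cylinder*.

**Remark 1.1.** For $\lambda=0$, the solutions are the self-shrinkers of mean curvature flow, and strong rigidity theorems hold. Brendle [Br] classified the embedded surfaces of genus zero. Perdomo and Wei [PW] proved that the embedded rotational torus is unique.

For $\lambda\ne0$ this rigidity is lost. In [CLW1], Cheng, Lai and Wei constructed non-convex embedded cylinders, and pairs of non-isometric tori with the same $\lambda$. In [CLW2, CLW3], they found non-round convex and mean convex spheres. The examples of [CLW1] are symmetric, so the equation alone cannot decide which symmetric sets have least perimeter.

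Without symmetry, the minimizers are half-spaces [ST, Bo]. Barthe [Ba] asked for the minimizers among symmetric sets, and Heilman [He] formulated the following answer.

**Conjecture.** *A symmetric set of least Gaussian perimeter for its Gaussian volume is a round cylinder or the complement of one.*

In [BJ], Barchiesi and Julin proved this for volumes close to $0$ or $1$. In [He], Heilman treated convex minimizers under additional integral curvature conditions. In [BCJ], Barchiesi, Cagnetti and Julin introduced a rearrangement for unconditional sets. Using it, Milman [Mi] recently proved the conjecture for $d=2$. He also reduced the case $d=3$ to unconditional sets, and left that case open.

In this paper, we settle the case $d=3$. The perimeter and the volume of $B_r^k\times\mathbb R^{d-k}$ are
$$p_k(r)=\frac{r^{k-1}e^{-r^2/2}}{2^{k/2-1}\Gamma(k/2)},\qquad V_k(r)=\int_0^rp_k .$$
Put $J_k=p_k\circ V_k^{-1}$ and $J=\min\{J_1,J_2,J_3\}$.

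**Theorem 1.1.** *Let $E\subset\mathbb R^3$ be a symmetric measurable set with $\gamma(E)=v\in(0,1)$. Then*
$$P(E)\ge J(\max\{v,1-v\}).$$
*If equality holds, then, up to a null set, $E$ or its complement is a round cylinder.*

**Remark 1.2.** In particular, no non-round λ-surface, including those of [CLW1], is a minimizer. Numerically, the ball is optimal for $1/2\le v\le0.646$, the solid cylinder from there up to $v\approx0.706$, and the slab afterwards.

One step of the proof holds in all dimensions. Let $v_*=V_3(\sqrt{3.2})=0.6381\ldots$.

**Theorem 1.2.** *For $d\ge3$ and $v\in[v_*,1)$, the least Gaussian perimeter of a symmetric set of volume $v$ in $\mathbb R^d$ is $J(v)$.*

**Remark 1.3.** Both theorems depend on Viana's theorem [V], which we quote and do not reprove. Theorem 1.2 follows from it by the classical passage from large spheres to Gauss space [ST, Bo]. That passage cannot reach volumes near $1/2$, where balls of higher dimension do better than $B^3$. For these volumes we use two further arguments.

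- At $v=1/2$, we transplant $E$ conformally to $\mathbb{RP}^6$.
- For $1/2<v<v_*$, we show that a counterexample would be convex, and would produce a stable hypersurface of a large projective space which is not a tube.

We do not prove the full conjecture for $d\ge4$.

## 2. Preliminaries

On a λ-hypersurface, let $A=d\nu$ be the shape operator, $u=\langle X,\nu\rangle$ and $\mathcal L=\Delta-\langle X^T,\nabla\rangle$. Integrals over $\Sigma$ are taken with the Gaussian weight. We use the standard identities (see [CW])
$$\begin{aligned}
&\mathcal LX=-X-\lambda\nu, &&\mathcal L\nu=-|A|^2\nu,\\
&\mathcal Lu=(1-|A|^2)u+\lambda, &&\mathcal LA=(1-|A|^2)A+\lambda A^2 .
\end{aligned}\tag{2.1}$$
The second variation of $P-\lambda\gamma$ along a variation with normal speed $f$ is
$$Q(f)=\int_\Sigma|\nabla f|^2-(1+|A|^2)f^2 .$$

Let $I(v)$ be the infimum of $P$ over symmetric sets of volume $v$ in $\mathbb R^3$. A *minimizer* is a set attaining it.

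**Lemma 2.1.** *The function $I$ is lower semicontinuous. The minimizers of volume $v$ form a non-empty compact subset of $L^1(\gamma)$. Each is bounded by a smooth properly embedded λ-surface, on which $Q(f)\ge0$ for all even compactly supported Lipschitz $f$ with $\int_\Sigma f=0$.*

*Proof.* The first two assertions follow from BV compactness. Perform volume-fixing variations simultaneously at $x$ and $-x$. They show that a minimizer is an almost minimizer of perimeter near every point other than $0$. Hence $\Sigma\setminus\{0\}$ is smooth and satisfies (1.1); see [Ma].

By symmetrizing vector fields, we see that the first variation formula, and so the monotonicity formula, also hold at $0$. If $0\in\Sigma$, a blow-up gives a non-trivial symmetric cone whose boundary is smooth and minimal away from $0$. Its link is one great circle, so the cone is a half-space, which is not symmetric. Thus $0\notin\Sigma$. The last assertion is the second variation formula. ∎

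We measure volume and perimeter in the unit sphere $\mathbb S^q$ with respect to its uniform probability measure. For $1\le k\le q$, a *$k$-tube* is a rotation of
$$\{(z',z'')\in\mathbb S^q\subset\mathbb R^k\times\mathbb R^{q+1-k}:|z'|<\sin\theta\}.$$
Its perimeter is the value at $\theta$ of the probability density on $(0,\pi/2)$ proportional to $\sin^{k-1}\theta\cos^{q-k}\theta$. Its volume is the corresponding distribution function.

We conclude this section with the three results that we quote.

**Theorem 2.1** (Viana [V]).

1. *An antipodally symmetric subset of $\mathbb S^q$ has perimeter at least that of some tube of the same volume.*
2. *Let $M\subset\mathbb{RP}^q$ be a closed connected embedded two-sided hypersurface of constant mean curvature, which is stable under volume-preserving variations. Then $M$ is the quotient of the boundary of a tube.*

**Theorem 2.2** (Milman [Mi]). *In $\mathbb R^2$, a symmetric set of least Gaussian perimeter for its volume is a centered disc, a symmetric strip, or the complement of one of them.*

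**Theorem 2.3** (Alexandrov; Han, Nadirashvili and Yuan [HNY]). *Let $F$ be smooth on $\mathbb R^3\setminus\{0\}$ and homogeneous of degree one. If $F$ solves a uniformly elliptic equation $a_{ij}\partial_{ij}F=0$, then $F$ is linear.*

## 3. A comparison of the round cylinders

With $v=V_k(r)$, differentiation gives
$$J_k'=\frac{k-1}r-r,\qquad -J_kJ_k''=1+\frac{k-1}{r^2}.\tag{3.1}$$

**Lemma 3.1.**

1. *$J_k'<0$ on $[1/2,1)$.*
2. *$J_k(v)\le J_k(1-v)$ for $v\ge1/2$.*
3. *If $j<k$, $J_k'(v)<0$ and $J_j(v)\le J_k(v)$, then $J_j<J_k$ on $(v,1)$.*

*Proof.* (1) This is clear for $k=1$. For $k\ge2$, the function $(\log p_k)''$ is increasing. Hence $p_k(\sqrt{k-1}+t)>p_k(\sqrt{k-1}-t)$ for $0<t<\sqrt{k-1}$, and the median exceeds $\sqrt{k-1}$.

For the other parts, note that if a quotient $f/g$ of positive functions has an interior local maximum with value $\kappa$, then at that point
$$f'=\kappa g',\qquad -ff''\ge\kappa^2(-gg'').\tag{3.2}$$

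(2) Since $J_1$ is decreasing, we may assume $k\ge2$. Take $f=J_k$ and $g(v)=J_k(1-v)$. The quotient equals $1$ at $1/2$ and tends to $0$ at $1$. At an interior maximum with $\kappa>1$ we would have $f',g'<0$. Then (3.1) gives $-ff''<2<-gg''$, contrary to (3.2).

(3) Take $f=J_j$ and $g=J_k$. Both are asymptotic to $(1-v)\sqrt{-2\log(1-v)}$ as $v\to1$. If the assertion fails, $f/g$ therefore has a local maximum $\kappa\ge1$ in $(v,1)$. There $f'\le g'<0$.

Where $J_k'<0$ and $k\ge2$, the number $y=(k-1)/r^2\in(0,1)$ satisfies
$$(J_k')^2=(k-1)\frac{(1-y)^2}{y}.$$
So $y$ increases with $k$ and decreases with $|J_k'|$. For $k=1$ we have $y=0$. Thus $-ff''<-gg''$, contrary to (3.2). ∎

Put $\tau_k=V_k(\sqrt{k+1/5})$, so that $v_*=\tau_3$.

**Lemma 3.2.** *For $k\ge3$, we have $\tau_{k+2}\le\tau_k$, and $J_k\le J_{k+2}$ on $[\tau_k,1)$.*

*Proof.* Let $\rho=r^2=k+1/5$, and define $R$ by $V_{k+2}(R)=\tau_k$. We have
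$$p_{k+2}(s)=\frac{s^2p_k(s)}k,\qquad V_k(s)-V_{k+2}(s)=\frac{p_{k+2}(s)}s.\tag{3.3}$$
Hence $\int_r^Rp_{k+2}=p_{k+2}(r)/r$. With $s^2=\rho+2t$ and $R^2=\rho+2T$, this reads
$$\int_0^T(1+2t/\rho)^{k/2}e^{-t}\,dt=1 .$$
The integrand lies between $1-(t/5+t^2)/3.2$ and $1$. Therefore $1\le T<1.4$, that is,
$$\rho+2\le R^2<k+3 .$$
In particular, $\tau_{k+2}\le\tau_k$ and $J_{k+2}'(\tau_k)<0$.

Let $G(s)=(s-r)(R-s)/s$, so that $G'=rR/s^2-1$. By (3.3) and an integration by parts,
$$\frac rk\bigl(p_{k+2}(R)-p_k(r)\bigr)=\int_r^Rp_{k+2}\,G'\,ds=\int_r^Rs^2p_{k+2}(s)\Bigl(1-\frac{k+1}{s^2}\Bigr)\,d\mu,$$
where $d\mu=s^{-2}(s-r)(R-s)\,ds$.

Both factors of the last integrand increase on $[r,R]$, because $R^2<k+3$. By Chebyshev's inequality, the integral is non-negative provided $\int d\mu\ge(k+1)\int s^{-2}d\mu$. Jensen's inequality and a direct computation give, respectively,
$$\int d\mu\ge\frac{(R-r)^3}6\cdot\frac4{(R+r)^2},\qquad\int s^{-2}d\mu=\frac{(R-r)^3}{6r^2R^2}.$$
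So it suffices to have $(k+1)(1/r+1/R)^2\le4$.

For $k=3$, this holds since $3.2^{-1/2}+5.2^{-1/2}<0.998$. For $k\ge4$, it follows from
$$\Bigl(\frac1r+\frac1R\Bigr)^2\le\frac{4(\rho+1)}{(\rho+1)^2-1}\qquad\text{and}\qquad\rho+1\ge5 .$$
Thus $J_k(\tau_k)\le J_{k+2}(\tau_k)$, and Lemma 3.1(3) finishes the proof. ∎

**Proposition 3.1.**

1. *$J_3<\min\{J_1,J_2\}$ on $[1/2,v_*]$.*
2. *$J_3\le J_k$ on $[v_*,1)$ for all $k\ge4$.*
3. *$J_1<J_3$ on $[V_3(2),1)$.*

*Proof.* We use the following values. In all tables, decimals are truncated.

| $k$ | $r$ | $V_k(r)$ | $p_k(r)$ |
|---|---|---|---|
| 3 | $\sqrt{3.2}$ | 0.6381 | 0.5154 |
| 1 | $0.92$ | 0.6424 | 0.5225 |
| 2 | $\sqrt{2.035}$ | 0.6385 | 0.5156 |
| 4 | $\sqrt{4.344}$ | 0.6385 | 0.5158 |
| 3 | $2$ | 0.7385 | 0.4319 |
| 1 | $1.12$ | 0.7372 | 0.4261 |

Each $J_k$ decreases on $[1/2,1)$, so the first four rows give $J_k(v_*)>J_3(v_*)$ for $k=1,2,4$. Lemma 3.1(3) then yields (1), and also (2) for $k=4$. Since $\tau_4=1-3.1e^{-2.1}<0.621<v_*$, Lemma 3.2 yields (2) for all larger $k$. The last two rows and Lemma 3.1(3) give (3). ∎

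**Proposition 3.2.** *If $E\subset\mathbb R^d$ is symmetric and $v=\gamma(E)\in[1/2,1)$, then $P(E)\ge\inf_kJ_k(v)$.*

*Proof.* Assume $P(E)<\infty$. Pull $E$ back by the projection from the sphere $\mathbb S^q(\sqrt q)$ to $\mathbb R^d$. This projection is $1$-Lipschitz. The density of the projected measure converges to the Gaussian density, and is bounded by a fixed multiple of it. So the lifted sets have volumes $v_q\to v$, and the upper limit of their perimeters is at most $P(E)$.

By Theorem 2.1(1), each of these perimeters is at least that of a $k_q$-tube of volume $v_q$. The latter is the density of the variable $\sqrt q\,\theta$ at its $v_q$-quantile. These densities are log-concave. After passing to a subsequence, one of the following occurs.

- $k_q=k$ is constant. The limit is $J_k(v)$.
- $q+1-k_q=j$ is constant. The limit is $J_j(1-v)$, which is at least $J_j(v)$.
- Both $k_q$ and $q+1-k_q$ tend to infinity. Near the mode, the second derivative of the logarithm of the density tends locally uniformly to $-2$. So the centered densities tend to that of $N(0,1/2)$. The same holds for $p_k$ as $k\to\infty$, and hence the limit is $\lim_kJ_k(v)$. ∎

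## 4. Behavior of symmetric sets of volume 1/2

Let $V_3(r_0)=1/2$ and $\rho_0=r_0^2$. This is the median of $\chi^2_3$, and $2.365<\rho_0<2.367$.

In $\mathbb S^6$, write $s=\sin\theta$. The $k$-tubes for $k=1,2,3$ have the following volumes and perimeters:
$$\begin{array}{lll}
k=1:&(15s-10s^3+3s^5)/8,&\tfrac{15}8\cos^5\theta,\\[2pt]
k=2:&1-\cos^5\theta,&5\sin\theta\cos^4\theta,\\[2pt]
k=3:&(5s^3-3s^5)/2,&\hat p(\theta)=\tfrac{15}2\sin^2\theta\cos^3\theta .
\end{array}$$
Let $\hat J_k(t)$ be the perimeter as a function of the volume $t$. It is concave, since the density is log-concave. The other tubes are complements of these. By Theorem 2.1(1), a symmetric set of volume $t$ in $\mathbb S^6$ has perimeter at least
$$\hat I(t)=\min_{k\le3}\min\{\hat J_k(t),\hat J_k(1-t)\}.$$

Define $\theta_0\in(0,\pi/2)$ by
$$\frac3{\cos\theta_0}-5\cos\theta_0=\rho_0-2.\tag{4.1}$$
Then $0.6737<\sin\theta_0<0.674$. The $3$-tube of radius $\theta_0$ therefore has volume $t_0\in(0.556,0.557)$ and perimeter $\hat p_0<1.374$.

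**Lemma 4.1.** *For $1/2\le t\le1$,*
$$\hat I(t)\ge\hat p_0+0.3\,(t_0-t)_+-3.2\,(t-t_0)_+ .$$

*Proof.* The formulas above give the following values.

| | $t=0.443$ | $t=0.5$ | $t=0.557$ |
|---|---|---|---|
| $\hat J_1$ | 1.60 | 1.52 | 1.43 |
| $\hat J_2$ | 1.4302 | 1.4131 | 1.3743 |
| $\hat J_3$ | 1.3891 | 1.3929 | 1.3734 |

By concavity, $\hat J_1,\hat J_2>1.374$ on $[0.443,0.557]$, and $\hat J_3>1.374$ on $[0.443,0.5]$. Hence $\hat I(t_0)=\hat p_0$. Also $\hat I(1/2)>1.392$ and $\hat I(1)=0$. The concave function $\hat I$ lies above its chords over $[1/2,t_0]$ and $[t_0,1]$, which proves the lemma. ∎

We now transplant sets from $\mathbb R^3$ to $\mathbb S^6$. Put $a=\tan^2(\theta_0/2)/\rho_0$, so that $0.0634<a<0.0636$. For $r<a^{-1/2}$, define $\theta(r)$ by $\tan(\theta/2)=\sqrt a\,r$. To $F\subset\mathbb R^3$ we associate
$$\hat F=\{(\xi\sin\theta(r),\,\eta\cos\theta(r)):\ \xi\in\mathbb S^2,\ \eta\in\mathbb S^3,\ r<a^{-1/2},\ r\xi\in F\}.$$

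Write $\rho=r^2$. The map $r\xi\mapsto(\theta,\xi)$ is a stereographic projection onto a hemisphere, and is conformal with factor
$$h=\frac{d\theta}{dr}=\frac{\sin\theta}r=\frac{2\sqrt a}{1+a\rho}.$$
Let $w=\hat p(\theta(r))/p_3(r)$, extended by zero for $r\ge a^{-1/2}$, and let $W=wh$. The perimeter and the volume of $\hat F$ are
$$\hat P(F)=\int_{\partial^*F}w\,dP,\qquad\hat V(F)=\int_FW\,d\gamma .$$
Put $w_0=w(r_0)$, $W_0=W(r_0)$ and
$$\chi(r)=0.006\,(1.13-r)_+ .$$

**Lemma 4.2.**

1. *$(1-\chi)w\le w_0$ everywhere.*
2. *$W\le W_0$ for $r\ge r_0$.*
3. *$0.3\,(W-W_0)>3.2\,\chi W+|\chi'|w$ for almost every $r<r_0$.*

*Proof.* The function $w$ is a constant multiple of $(1-a\rho)^3(1+a\rho)^{-5}e^{\rho/2}$. Condition (4.1) says that $w'(r_0)=0$. Hence, with $\rho_1=4-\rho_0$,
$$\frac{d\log w}{d\rho}=\frac{a^2(\rho_0-\rho)(\rho-\rho_1)}{2(1-a^2\rho^2)}.\tag{4.2}$$
For $r\ge r_0$, both $w$ and $h$ decrease. This proves (2), and (1) in this range.

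Let $r<r_0$. The factor $(1-a^2\rho^2)^{-1}$ is increasing, so replacing it by its value at $\rho_1$ can only decrease (4.2). Integrating, we get
$$\log\frac w{w_0}\le\frac{a^2(\rho_0-\rho)^2(6-2\rho_0-\rho)}{6(1-a^2\rho_1^2)}\le0.0007\,(\rho_0-r^2)^2(1.13+r)(1.13-r)_+ .$$
Moreover,
$$(\rho_0-r^2)^2(1.13+r)\le1.13\,\rho_0^2\exp\Bigl(\frac r{1.13}-\frac{2r^2}{\rho_0}\Bigr)<8 .$$
Thus $\log(w/w_0)\le\chi$, and (1) follows.

On $[0,\rho_0]$, the right side of (4.2) is less than $0.0003$. Also $a/(1+a\rho_0)>0.055$. With $Y=\rho_0-\rho$, we obtain
$$\frac{W_0}W\le(1-0.055\,Y)e^{0.0003Y}\le1-0.054\,Y .$$
This proves (3) for $r>1.13$.

For $r<1.13$ we have $h>0.465$. After dividing (3) by $W$, it suffices to show
$$0.0162\,(2.365-r^2)>0.0192\,(1.13-r)+0.013 .$$
This holds at $r=0$ and at $r=1.13$, and therefore in between by concavity. ∎

**Proposition 4.1.** *If $E\subset\mathbb R^3$ is symmetric and $\gamma(E)=1/2$, then $P(E)\ge J_3(1/2)$. Equality holds only for $B_{r_0}$ and its complement.*

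*Proof.* Assume $P(E)<\infty$. Replacing $E$ by its complement if necessary, assume also $\hat V(E)\ge1/2$. Let $\sigma(r)$ be the proportion of $\partial B_r$ which lies outside $E$. Since $\gamma(E)=\gamma(B_{r_0})$, Lemma 4.2(2) and (3) give
$$D:=t_0-\hat V(E)\ge\int_0^{r_0}(W-W_0)\,\sigma p_3\,dr\ge0 .$$

The weight $w$ exceeds $w_0$ near the origin. We compensate for this by filling in a ball of random radius. For $b=0$ and almost every $b>0$, apply Lemma 4.1 to $E\cup B_b$. It gives
$$\int_{\partial^*E\setminus B_b}w\,dP+w(b)\sigma(b)p_3(b)\ \ge\ \hat p_0+0.3\,D-3.2\int_0^bW\sigma p_3\,dr .$$
Average over $b$ with respect to the probability measure which has mass $1-\chi(0)$ at $0$ and density $|\chi'|$ on $(0,\infty)$. The event $b>r$ has probability $\chi(r)$. By Lemma 4.2(1),
$$w_0P(E)\ge\hat p_0+\int_0^{r_0}\bigl[0.3\,(W-W_0)-3.2\,\chi W-|\chi'|w\bigr]\sigma p_3\,dr .$$
The bracket is positive, and $\hat p_0=w_0J_3(1/2)$. This proves the inequality. Equality forces $\sigma=0$ almost everywhere on $(0,r_0)$, and so $E=B_{r_0}$. ∎

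## 5. A classification of the minimizers at admissible volumes

**Definition 5.1.** A volume $v>1/2$ is *admissible* if there is $\lambda_0<0$ such that every minimizer of volume $v$ has $\lambda\le\lambda_0$ and
$$Q(f)\ge-2\int_\Sigma f^2\quad\text{for all even compactly supported Lipschitz }f.\tag{5.1}$$

Throughout this section, $v$ is admissible. Our first lemma uses the Simons identity in the manner of [CM, He].

**Lemma 5.1.** *Every minimizer $E$ of volume $v$ is convex, and $u>0$ on its boundary. If $E$ is bounded, then $A>0$.*

*Proof.* Let $\kappa_1$ be the least principal curvature. By (2.1),
$$\mathcal L\kappa_1\le(1-|A|^2)\kappa_1+\lambda\kappa_1^2\tag{5.2}$$
in the barrier sense, and hence weakly. So the even function $f=(-\kappa_1)_+$ satisfies $\mathcal Lf\ge(1-|A|^2)f-\lambda f^2$ weakly.

Let $\eta$ be a radial cut-off function. Applying (5.1) to $\eta$ shows that $\int_\Sigma|A|^2<\infty$. Applying it to $\eta f$ gives
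$$0\le\int_\Sigma|\nabla(\eta f)|^2+(1-|A|^2)\eta^2f^2\le\int_\Sigma f^2|\nabla\eta|^2+\lambda\int_\Sigma\eta^2f^3 .$$
Letting $\eta\to1$, we get $f=0$.

Thus $\overline E$ is locally convex, and so each of its components is convex. Since $u=H-\lambda>0$, each component contains the origin. Hence there is only one.

If $E$ is bounded, then $\kappa_1>0$ at a point farthest from the origin. The strong maximum principle for (5.2) gives $\kappa_1>0$ everywhere. ∎

The next proof follows Hilbert's continuity method for the Brunn–Minkowski inequality.

**Lemma 5.2.** *Let $E$ be a bounded minimizer of volume $v$.*

1. *There is $c>0$ such that $Q(f)+2\int_\Sigma f^2\ge c\int_\Sigma f^2$ for all $f$.*
2. *The form $Q(f)+\int_\Sigma f^2$ is non-negative on odd functions. Its kernel there is spanned by $\nu_1,\nu_2,\nu_3$.*

*Proof.* By (2.1),
$$Q(f)+2\int_\Sigma f^2=\int_\Sigma u^2|\nabla(f/u)|^2-\lambda\int_\Sigma\frac{f^2}u ,$$
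which gives (1).

For (2), transfer the form to $(\mathbb S^2,g)$ by the Gauss map. It becomes
$$\int_{\mathbb S^2}T(\nabla f,\nabla f)-(\operatorname{tr}T)f^2,\qquad T=\varphi\,\frac{A^2}{\det A},$$
where $\varphi$ is the Gaussian density on $\Sigma$. The tensor $T$ is positive definite and invariant under the antipodal map. By (2.1), all linear functions lie in the kernel. This says exactly that $\operatorname{div}T=0$.

Consider the forms defined by $T_t=(1-t)T+tg$, for $0\le t\le1$. Since $\operatorname{div}T_t=0$, their kernels consist of the solutions of
$$\operatorname{tr}\bigl(T_t(\nabla^2f+fg)\bigr)=0 .$$
The extension of such an $f$ which is homogeneous of degree one solves a uniformly elliptic equation. So it is linear by Theorem 2.3.

The kernel thus has dimension three for all $t$, and the number of negative eigenvalues on odd functions is independent of $t$. At $t=1$ that number is zero. ∎

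Let $\mathcal N$ be the set of bounded minimizers of volume $v$ which are not centered balls. The test functions below come from linear deformations, which are also used in [Mi].

**Lemma 5.3.** *The set $\mathcal N$ is compact in $L^1(\gamma)$, and has positive distance from the other minimizers of volume $v$.*

*Proof.* By Lemma 2.1, it suffices to show that $\mathcal N$ is open and closed among the minimizers. It is open because all of them are convex. To show that it is closed, we exclude two kinds of limits.

*Unbounded limits.* Let $E\in\mathcal N$. Write $\mathbb E$ for the average over $\Sigma$, and put
$$K=\mathbb E[X\otimes\nu]=\frac1{P(E)}\int_E(\mathrm{Id}-x\otimes x)\,d\gamma .$$
Choose coordinates in which $K$ is diagonal, and let $k=K_{ii}$. The Gaussian measure of the slice $E\cap\{x_i=t\}$ is an even, log-concave, non-constant function of $t$. Hence $k>0$.

By (2.1),
$$(\mathcal L+|A|^2+1)(x_i\nu_j)=2A_{ij}-\lambda\nu_i\nu_j,\qquad\mathbb E[A_{ij}]=K_{ij}+\lambda\,\mathbb E[\nu_i\nu_j],$$
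where $A$ is extended by $A\nu=0$. The functions $x_i\nu_j-K_{ij}$ are even and have mean zero. Therefore
$$\begin{aligned}
0\le\frac1{P(E)}\sum_jQ(x_i\nu_j-K_{ij})&=\lambda k+2k\bigl(2k+\lambda\,\mathbb E[\nu_i^2]\bigr)-k^2\bigl(1+\mathbb E|A|^2\bigr)\\
&\le\lambda k+3k^2 .
\end{aligned}$$
So $K\ge\frac13|\lambda_0|\,\mathrm{Id}$, and this bound passes to $L^1(\gamma)$ limits of minimizers. An unbounded symmetric convex set splits off a line, along which $K$ vanishes. Such a set is therefore not a limit of $\mathcal N$.

*Balls.* If $B_r$ is a minimizer, then $r<2$ by Proposition 3.1(3). On spherical harmonics of degree $l\ge2$, the form $Q$ has eigenvalue
$$\frac{l(l+1)-2}{r^2}-1>0 .$$
By the inverse function theorem, $\partial B_r$ is isolated among even normal graphs which satisfy (1.1) for some $\lambda$ and enclose volume $v$. Convex minimizers converging to $B_r$ converge smoothly, by regularity theory [Ma]. So $B_r$ is not a limit of $\mathcal N$. ∎

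**Proposition 5.1.** *If $v$ is admissible, every minimizer of volume $v$ is a round cylinder.*

*Proof.* An unbounded minimizer has the form $E'\times\mathbb R$, where $E'$ is a convex minimizer in the plane. By Theorem 2.2, it is a round cylinder. It remains to prove that $\mathcal N$ is empty. Suppose that it is not.

*Step 1. We select nearby solutions in spheres*, in the spirit of [CL]. Let $S_m\subset\mathbb R^3\times\mathbb R^m$ be the sphere of radius $\sqrt m$. For $F\subset\mathbb R^3$, let $\mathcal V_m(F)$ and $\mathcal P_m(F)$ be the normalized volume and perimeter of
$$\tilde F=\{(x,y)\in S_m:x\in F\}.$$
These are the volume and perimeter of $F$ for the metric and the weight
$$dx^2+\frac{\langle x,dx\rangle^2}{m-|x|^2},\qquad c_m\Bigl(1-\frac{|x|^2}m\Bigr)^{(m-1)/2}.$$
As $m\to\infty$, they converge to the Euclidean metric and the Gaussian density, smoothly on compact sets.

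By Lemma 5.3 and convexity, there are radii with $B_{2R_1}\subset E\subset B_{R_2/2}$ for all $E\in\mathcal N$. Let $\varepsilon>0$ be smaller than the distance from $\mathcal N$ to the other minimizers. Let $F_m$ minimize $\mathcal P_m$ among symmetric sets satisfying
$$B_{R_1}\subset F\subset B_{R_2},\qquad\mathcal V_m(F)=v,\qquad\operatorname{dist}_{L^1(\gamma)}(F,\mathcal N)\le\varepsilon .$$
For large $m$, a slight dilation of a member of $\mathcal N$ is a competitor. Hence $\limsup\mathcal P_m(F_m)\le I(v)$. A subsequence converges to a minimizer $E$ within distance $\varepsilon$ of $\mathcal N$. Thus $E\in\mathcal N$, and the distance constraint is eventually inactive.

The obstacles are smooth, and volume-fixing variations can be made near $\partial E$. So the $F_m$ are almost minimizers of perimeter with uniform constants. By regularity theory [Ma], $\partial F_m$ converges to $\Sigma=\partial E$ as a $C^{1,\alpha}$ graph. The obstacles are then inactive too, and Schauder estimates give smooth convergence.

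Consequently, $M_m=\partial\tilde F_m\cong\partial F_m\times\mathbb S^{m-1}$ is a smooth closed connected hypersurface of constant mean curvature. Its quotient in $\mathbb{RP}^{m+2}$ is embedded and two-sided.

*Step 2. The quotient is stable for large $m$.* Let $Q_m$ be the index form of $M_m$ on functions of $x$ alone. Its coefficients converge to those of $Q$. Indeed, the Ricci curvature of $S_m$ tends to $1$, and the $m-1$ principal curvatures in the $y$-directions are $O(1/m)$.

Expand an even function on $M_m$ into terms $f(x)Y(y/|y|)$, where $Y$ runs through an orthonormal basis of spherical harmonics. If $Y$ has degree $l$, then $f$ has parity $(-1)^l$. The index form is the sum of the terms
$$Q_m(f)+l(l+m-2)\int_{\partial F_m}\frac{f^2}{m-|x|^2},\tag{5.3}$$
and the volume constraint concerns only $l=0$. We check that each term is non-negative.

- For $l=0$ and $f$ of mean zero, this follows from the minimality of $F_m$.
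- For $l\ge2$, the added potential is at least $2$. Lemma 5.2(1) shows that (5.3) is non-negative for large $m$, uniformly in $l$.
- For $l=1$, the form (5.3) converges to $Q(f)+\int_\Sigma f^2$. By Lemma 5.2(2), its fourth eigenvalue on odd functions is positive for large $m$. The rotations of $S_m$ in the $(x_i,y_j)$-planes give Jacobi fields $\sqrt m\,f_i(x)\,y_j/|y|$, where $f_i$ is odd and $f_i\to\nu_i$. So there are three independent odd functions in the kernel. The first three eigenvalues are therefore zero.

*Step 3. Conclusion.* By Theorem 2.1(2), $M_m$ bounds a tube, associated with an orthogonal splitting $\mathbb R^{m+3}=U\oplus U^\perp$. The group $SO(m)$ preserves $M_m$. Being connected, it preserves both summands. Hence one of them, say $U$, is contained in $\mathbb R^3$.

Since $\partial F_m\subset B_{R_2}$, we must have $U=\mathbb R^3$. Thus $F_m$ is a centered ball, and so is its limit $E$. This contradicts $E\in\mathcal N$. ∎

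## 6. Proof of the theorems

*Proof of Theorem 1.2.* By Proposition 3.1(2), we have $\inf_kJ_k=J$ on $[v_*,1)$. Proposition 3.2 gives the lower bound, and a round cylinder attains it. ∎

*Proof of Theorem 1.1.* By taking complements, we may assume $v\ge1/2$. Proposition 4.1 proves the theorem for $v=1/2$. Theorem 1.2 gives $I=J$ on $[v_*,1)$, and Proposition 3.1(1) gives $J=J_3$ on $[1/2,v_*]$.

*The inequality.* We compare profiles as in [BP]. Put
$$\kappa=\min_{[1/2,\,v_*]}\frac I{J_3}\in(0,1].$$
We claim that every $v\in(1/2,v_*)$ at which this minimum is attained is admissible.

Let $E$ be a minimizer of such a volume $v=V_3(r)$. It minimizes $P(F)-\kappa J_3(\gamma(F))$ among all symmetric sets $F$ of volume near $v$. The first variation gives $\lambda=\kappa J_3'(v)<0$. The second variation, the Cauchy–Schwarz inequality and (3.1) give, for even $f$,
$$Q(f)\ge\kappa J_3''(v)\Bigl(\int_\Sigma f\Bigr)^2\ge\kappa^2J_3(v)J_3''(v)\int_\Sigma f^2=-\kappa^2\Bigl(1+\frac2{r^2}\Bigr)\int_\Sigma f^2 .$$
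Since $r^2>2$ and $\kappa\le1$, this implies (5.1), and the claim follows.

Suppose $\kappa<1$. The quotient $I/J_3$ equals $1$ at both endpoints, so the minimum is attained at an interior volume $v$. By Proposition 5.1, the minimizers of that volume are round cylinders. Then $I(v)\ge J(v)=J_3(v)$, a contradiction. Hence $I=J$ on $[1/2,1)$.

*The equality case.* By Proposition 5.1, it suffices to show that every $v>1/2$ is admissible. For $v<v_*$, this is the claim above with $\kappa=1$.

Let $v\ge v_*$, and let $E$ be a minimizer of volume $v$. For small $t>0$, a variation of $E$ has volume $v-t$ and perimeter $J(v)-\lambda t+O(t^2)$. This perimeter is at least $J(v-t)$. Hence $\lambda\le J'(v-)$, which is negative by Lemma 3.1(1).

By Theorem 1.2, the set $E\times\mathbb R$ is a minimizer in $\mathbb R^4$. For even $f$, test its stability with $f(x)g(x_4)$, where $g$ is even, compactly supported and of Gaussian mean zero. Let $g$ tend to $x_4^2-1$, whose Gaussian Rayleigh quotient is $2$. We obtain (5.1), so $v$ is admissible. This completes the proof of Theorem 1.1. ∎
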